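\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\p}{\partial}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}

\begin{document}
\title[Stable desingularization of psc $4$-manifolds]{Stable desingularization of positive scalar curvature $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a uniformly Euclidean metric on a closed oriented $4$-manifold $M$. Suppose $g$ is smooth and has positive scalar curvature (psc) outside a compact set $S$ of vanishing $\frac32$-dimensional Hausdorff measure. Given any neighborhood of $S$, we show that some $M\#k(S^2\times S^2)$ carries a smooth psc metric equal to $g$ outside that neighborhood. Thus the existence part of Schoen's conjecture on singular metrics holds stably for all oriented $4$-manifolds. Alternatively, $S$ can be traded for finitely many orbifold points without changing rational homology. As applications, the index-theoretic and Seiberg--Witten obstructions to psc, and LeBrun's sharp scalar curvature estimate, extend to these singular metrics.
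\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Results}

Many closed manifolds admit no smooth metric of positive scalar curvature (psc). One would like to know how large a singular set a metric may have before the obstructions are lost. Following Li--Mantoulidis \cite{LM}, we call a measurable metric $g$ on a closed manifold $M$ \emph{uniformly Euclidean}, and write $g\in L^\infty_E(M)$, if it lies between two smooth Riemannian metrics. Recall that the Yamabe invariant $\sigma(M)$ is positive exactly when $M$ has a smooth psc metric. Schoen proposed the following.

\begin{conjecture}[{\cite[Conjecture 1.5]{LM}}]\label{con}
Suppose $\sigma(M)\le0$ and $S\subset M$ is a closed submanifold of codimension at least $3$. Then every $g\in L^\infty_E(M)\cap C^\infty(M\setminus S)$ with $R_g\ge0$ on $M\setminus S$ is Ricci-flat and extends smoothly across $S$.
\end{conjecture}

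The conjecture has an existence part, that a singular psc metric yields a smooth one, and a regularity part concerning Ricci-flat metrics. It is true in dimension $3$ \cite{LM}, while Cecchini--Frenck--Zeidler \cite{CFZ} showed that the existence part fails in every dimension $n\geq8$. In dimension $4$, Antonelli--Sz\'ekelyhidi \cite{AS} proved the regularity part, allowing a change of smooth structure. The existence part is known for continuous metrics and for metrics sufficiently close to a smooth one, see \cite{LT,AS}.

For general uniformly Euclidean psc metrics on oriented $4$-manifolds, Kazaras \cite[Theorem A]{Kaz} proved a desingularization theorem. If $S$ is a finite disjoint union of points and smooth circles, he constructs a smooth psc manifold $\overline M$ and a degree-one map $\overline M\to M$ which is conformal away from $S$. The topology of $\overline M$ is otherwise uncontrolled, and the application is to enlargeable $M$. Non-existence results for tori and enlargeable manifolds have since been extended to all dimensions and to larger singular sets by Wang--Wang--Xie \cite{WWX} and Bi--Zhu \cite{BZ}. In dimension $4$, Bi--Zhu allow $S$ to have Assouad dimension less than $\frac32$. They give evidence that this is the natural threshold, and ask whether Hausdorff dimension can be used instead.

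Our main result identifies the diffeomorphism type of a desingularization, and applies to a larger class of singular sets. We call a compact subset $S$ of a $4$-manifold \emph{thin} if $\cH^{3/2}(S)=0$. Points, circles, smooth graphs, and all compact sets of Hausdorff dimension less than $\frac32$ are thin. Throughout, $M$ is a closed connected oriented smooth $4$-manifold.

\begin{theoremA}
Let $S\subset M$ be thin, and suppose $g\in L^\infty_E(M)\cap C^\infty(M\setminus S)$ has $R_g>0$ on $M\setminus S$. Let $U$ be any open neighborhood of $S$.
\begin{enumerate}
\item For some $k\geq0$, the manifold $M\#k(S^2\times S^2)$, with the sums formed inside $U$, has a smooth psc metric which equals $g$ on $M\setminus U$.
\item There is a closed oriented psc orbifold $\widehat M$ with finitely many singular points, and a degree-one map $F:\widehat M\to M$ which is an isometry over $M\setminus U$ and an isomorphism on rational homology.
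\end{enumerate}
\end{theoremA}

Nothing beyond $g\in L^\infty_E(M)$ is assumed about the behavior of $g$ near $S$. Collapsing the new summands in (1) recovers Kazaras's theorem. The analogue of (1) is false in dimensions $n\ge8$, since a summand $S^2\times S^{n-2}$ can be removed by a psc surgery and the examples of \cite{CFZ} apply. Part (2) shows that the growth of $b_2$ discussed in \cite{Kaz} can be avoided if orbifold points are permitted.

\begin{corA}
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] no manifold $M\#k(S^2\times S^2)$ admits a psc metric;
\item[(ii)] some finite cover of $M$, with one of its orientations, has $b^+\geq2$ and a non-zero Seiberg--Witten invariant.
\end{enumerate}
If $S$ is thin and $g\in L^\infty_E(M)\cap C^\infty(M\setminus S)$ has $R_g\geq0$ on $M\setminus S$, then $g$ is Ricci-flat there. If $S$ is a union of finitely many points and smooth circles, then $g$ extends smoothly, possibly for a different smooth structure on $M$.
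\end{corA}

Condition (i) holds for enlargeable manifolds and for spin manifolds with non-zero Rosenberg index, in particular those with non-zero signature. Condition (ii) covers $K3\#\overline{\mathbb{CP}}{}^2$, the test case raised in \cite{Kaz}. The last assertion of Corollary A is an application of \cite{AS}.

There are related obstructions to complete metrics of uniformly positive scalar curvature on open $4$-manifolds. Following \cite{CMM}, Chen \cite{Chen} obtained one from Seiberg--Witten invariants, and Kumar--Zhang obtained one from the signature of a punctured spin manifold, see \cite[\S1]{Chen}. For points and circles, case (ii) can also be deduced by combining Chen's theorem with the cutting argument of \cite{Kaz}.

Our construction is local, so it also applies when the scalar curvature is negative somewhere. Write $R_-=\max(-R,0)$.

\begin{corB}
Suppose $b^+(M)\geq2$, and let $\kappa\in H^2(M;\mathbb R)$ lie in the convex hull of the Seiberg--Witten basic classes. If $S$ is thin and the scalar curvature of $g\in L^\infty_E(M)\cap C^\infty(M\setminus S)$ is bounded below, then
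\[
\int_{M\setminus S}(R_g)_-^2\,dV_g\geq32\pi^2\kappa^2 .
\]
\end{corB}

For smooth metrics this is due to LeBrun \cite{Le1,Le2}. If $M$ is a complex surface of general type with $b^+\geq 2$, one may take $\kappa$ to be the canonical class of its minimal model. The right-hand side is then $\sigma(M)^2$ by \cite{Le1}, so the estimate is sharp.

Our second main result supplies the topological control in Theorem A. Call a metric \emph{collared} if it is a product near the boundary. Kazaras \cite[Theorem B]{Kaz} showed that oriented psc $3$-manifolds bound collared psc $4$-manifolds. We need a spin filling in a prescribed bordism class.

\begin{theoremB}
Let $A$ be a compact spin $4$-manifold whose intersection form on $H_2(A;\Q)$ vanishes, and let $\gamma$ be a psc metric on $\p A$. Let $f:A\to N$ be a map to a space homotopy equivalent to a finite $1$-complex. Then $(A,f)$ is spin bordant, relative to the boundary, to a pair $(X,f')$ where $X$ has a collared psc metric extending $\gamma$.
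\end{theoremB}

\subsection{Structure of the paper and further discussion}
Section \ref{s:back} collects the results we quote. Theorem B is proven in Section \ref{s:B}. We build spin psc fillings of spherical space forms from weighted projective planes, and compute their total signature with the orbifold $10/8$ inequality. Theorem A is proven in Section \ref{s:A} and the corollaries in Section \ref{s:cors}. Two topological arguments are left to the Appendix.

As in \cite{LM,Kaz}, we enclose $S$ by a stable minimal hypersurface and replace the region behind it. To find a barrier around a thin set we use a weighted $\mu$-bubble, a tool also used in \cite{BZ}. The idea that one-sided minimality of a $\mu$-bubble makes the conformal Robin form positive is due to Wang--Zhu, as presented in \cite[\S2]{Chen}. We use a weighted form of it at the borderline exponent, and a De Giorgi iteration shows that the bubble encloses $S$. Filling by cones and $1$-handles comes from Bamler--Li--Mantoulidis \cite{BLM}.

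We do not prove that one can take $k=0$, so we do not settle Conjecture \ref{con} for all $4$-manifolds. The next observation, an application of Mazur's swindle \cite{Maz}, indicates one difficulty. A similar use of exotic spheres in high dimensions appears in \cite{CFZ}.

\begin{prop}\label{p:mazur}
If $Z\#Z'$ is diffeomorphic to $S^4$, then $Z$ has a uniformly Euclidean metric which is smooth and psc away from one point.
\end{prop}

Such $Z$ are exactly the manifolds obtained by capping off one side of a smooth $3$-sphere in $S^4$. Even for a single singular point, therefore, Conjecture \ref{con} would put a psc metric on every potential counterexample to the smooth Schoenflies conjecture. We know of no way to do this.

\section{Background}\label{s:back}

All orbifolds below have isolated singular points. We use the conventions $\Delta=\operatorname{div}\nabla$ and $H=\operatorname{div}n$, where $n$ is the outward normal of a boundary. In dimension $4$,
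\begin{equation}\label{e:conf}
R_{v^2g}=v^{-3}(-6\Delta v+R_gv),\qquad H_{v^2g}=v^{-2}(3\p_nv+H_gv).
\end{equation}

\subsection{Surgery and collars}\label{s:surgery}
Surgery in codimension at least $3$ preserves psc, and changes the metric only near the surgery sphere \cite{GL,SY}. Its trace carries a collared psc metric, and psc metrics joined by a path of psc metrics are joined by a collared psc cylinder \cite{Gajer}. The construction of \cite{GL} at a point is equivariant. Hence deleting small balls about the singular points of a collared psc orbifold leaves a manifold with a collared psc metric, round on the new boundary components. Conversely, a round boundary component $S^3/\Gamma$ can be capped by a rotationally symmetric collared psc metric on the cone $D^4/\Gamma$.

\begin{lemma}[{\cite[\S3]{BLM}}]\label{l:collar}
Let $\Sigma$ be a closed stable minimal hypersurface bounding a domain $W$ in a Riemannian $4$-manifold, with $R>0$ near $\Sigma$. The metric of $W$ can be changed in an arbitrarily small neighborhood of $\Sigma$ so that it is collared and remains psc in that neighborhood.
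\end{lemma}

\begin{proof}
We recall the construction to show that it is local. Let $\gamma$ be the induced metric and $\varphi>0$ a first Jacobi eigenfunction on each component. Stability gives $R_\gamma-2\Delta\varphi/\varphi>0$. So $\gamma+\varphi^2dt^2$ is psc, and $\gamma$ is conformal to a psc metric. For functions $\alpha,\beta$ on $\Sigma$, the scalar curvature of $e^{2\alpha}\gamma+e^{2\beta}dt^2$ is $e^{-2\alpha}$ times
\[
R_\gamma-4\Delta\alpha-2\Delta\beta-2\big(|\nabla\alpha|^2+\langle\nabla\alpha,\nabla\beta\rangle+|\nabla\beta|^2\big),
\]
which is concave in $(\alpha,\beta)$. A slow linear interpolation therefore gives a psc cylinder which starts as $\gamma+\varphi^2dt^2$ and ends as a product. Attach it to $W$. The two boundaries are isometric and minimal, so by \cite{BH} the union can be smoothed to a psc metric in an arbitrarily small neighborhood of $\Sigma$.
\end{proof}

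\subsection{Psc $3$-manifolds}\label{s:three}
By Perelman's work, a closed connected oriented psc $3$-manifold is a connected sum of spherical space forms and copies of $S^1\times S^2$. Marques \cite{Mar} showed that its space of psc metrics is path connected modulo diffeomorphisms.

Together with Section \ref{s:surgery}, this gives the following for every closed oriented psc $3$-manifold $(\Sigma,\gamma)$. There is a collared psc cobordism $T$ from a disjoint union $Y$ of round space forms to $(\Sigma,\gamma)$, obtained from $Y\times[0,1]$ by attaching $1$-handles. Capping $Y$ by cones gives a collared psc orbifold $K$ with boundary $(\Sigma,\gamma)$. As $K$ retracts to a graph, duality gives
\begin{equation}\label{e:K}
H_2(K,\Sigma;\Q)\cong H^2(K;\Q)=0 .
\end{equation}

\subsection{Spin orbifolds}
Spin structures on $S^3/\Gamma$ correspond to lifts of $\Gamma\subset SO(4)$ to $\mathrm{Spin}(4)$, so each extends over the orbifold $D^4/\Gamma$. For a closed spin $4$-orbifold $O$, Kawasaki's index theorem \cite{Kaw} reads
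\begin{equation}\label{e:index}
\ind D_O=-\tfrac18\Big(\sign(O)+\sum_i\delta(Y_i)\Big).
\end{equation}
Here $D_O$ is the Dirac operator, the $Y_i$ are the links of the singular points, and $\delta(Y_i)$ depends only on $Y_i$ as an oriented spin space form. If $O$ is psc, the index vanishes by the Lichnerowicz formula. We will also use the orbifold $10/8$ inequality. See \cite{Ue} for both formulas in this form.

\begin{theorem}[Fukumoto--Furuta \cite{FF}]\label{t:FF}
Let $O$ be a closed connected spin $4$-orbifold with $b_1(O)=0$. Then either $\ind D_O=0$ or $1-b^-(O)\le\ind D_O\le b^+(O)-1$.
\end{theorem}

Spin surgery on a loop which is non-zero in $H_1(O;\Q)$ lowers $b_1$ and preserves $b^\pm$ and the index. Consequently \emph{every closed spin $4$-orbifold with $b_2=0$ has $\ind D=0$.}

\subsection{Thin sets}\label{s:thin}
Balls $B(x,r)$ are taken in a fixed smooth background metric. A thin set $S$ has finite covers by balls $B(x_i,r_i)$, $x_i\in S$, with $\sum r_i^{3/2}$ arbitrarily small. It follows that $S$ has arbitrarily small neighborhoods of arbitrarily small boundary area. There are also Lipschitz functions $\chi$, equal to $0$ near $S$ and to $1$ outside a given neighborhood, with $\int|\nabla\chi|^2$ arbitrarily small. Since $\cH^3(S)=0$, the set $S$ disconnects no connected open set.

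A \emph{$1$-handlebody} will mean a finite disjoint union of manifolds $\natural^l(S^1\times D^3)$, $l\geq0$. The next lemma is proven in the Appendix.

\begin{lemma}\label{l:handle}
Every neighborhood of a thin set $S\subset M$ contains a $1$-handlebody $N$ with $S\subset\Int N$.
\end{lemma}

For $g\in L^\infty_E(M)$, the Laplacian is a uniformly elliptic operator in divergence form. We use the De Giorgi--Nash--Moser estimates and the Green's function bounds of \cite{LSW}. In particular, let $-\Delta w=f\geq0$ on $N$ with $w|_{\p N}=0$ and $f$ bounded. Then $w$ is continuous and non-negative, and
\begin{equation}\label{e:green}
\|w\|_{L^1}\le C\|f\|_{L^1},\qquad \|w\|_{L^\infty}\le C\|f\|_{L^3},\qquad
\inf_{B(x,4r)}w\geq \frac{c}{r^{2}}\int_{B(x,r)}f
\end{equation}
for $x\in S$ and all small $r$.

\section{Proof of Theorem B}\label{s:B}

Call a round spin space form \emph{fillable} if it bounds a compact spin manifold with a collared psc metric. This property is unaffected by scaling or by reversing the orientation.

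\begin{prop}\label{p:fill}
Every spin spherical space form $S^3/\Gamma$ is fillable.
\end{prop}

\begin{proof}
First let $\Gamma$ be cyclic of order $p$. We use induction on $p$, the case $p=1$ being clear. For $p\geq2$ we may take $\Gamma$ to be generated by $\operatorname{diag}(\zeta,\zeta^q)$, where $\zeta=e^{2\pi i/p}$, $0<q<p$ and $\gcd(p,q)=1$. Choose $q'\in\{q,q-p\}$ with $1+q'+p$ even. Let $O$ be the quotient of the round $S^5\subset\mathbb C^3$ by the circle acting with weights $(1,q',p)$. It has positive curvature by O'Neill's formula. The point $[0,0,1]$ has link $S^3/\Gamma$, and the only other possible singular point has cyclic group of order $|q'|<p$.

The bundle $S^5\times\mathbb C^3$ is equivariantly the sum of the horizontal bundle and two trivial real lines. Since the sum of the weights is even, the circle lifts to $\mathrm{Spin}(6)$, so $O$ is spin. The spin structure on $S^3/\Gamma$ is determined by lifting the path of rotations with angles $(s,q's,ps)$, $0\le s\le2\pi/p$. If $p$ is odd, then one choice of $q'$ is allowed, and $S^3/\Gamma$ has only one spin structure. If $p$ is even, both choices are allowed. The two paths differ by a full rotation, so they give the two spin structures. Thus the given spin structure occurs. Deleting balls about the singular points of $O$ and filling the second link by induction proves the cyclic case.

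Now let $\Gamma$ be non-cyclic. Up to orientation we may assume $\Gamma\subset U(2)$, see \cite[\S4]{Scott}. Let $C=\Gamma\cap U(1)$ be the subgroup of scalars, and put $G=\Gamma/C\subset SO(3)$. If $G$ were cyclic, then $\Gamma$ would be abelian, and an abelian group acting freely and linearly on $S^3$ is cyclic. So $G$ is non-cyclic, and therefore contains an involution.

Let $E$ be the disc bundle bounded by the circle bundle $S^3/C\to S^2$, and let $\vartheta$ be the standard connection form. Give $E$ the $U(2)$-invariant metric $dr^2+\phi(r)^2\vartheta^2+g_{S^2}$, where $\phi$ is concave, closes the fibers smoothly at $r=0$, and is constant near $\p E$. Its scalar curvature is $R_{S^2}-2\phi''/\phi-O(\phi^2)$, which is positive if $\phi$ is small. The boundary metric is joined to a round one through invariant psc Berger metrics. The group $G$ acts freely off the zero section, and by rotations on it. Hence $E/G$ is a collared psc orbifold with boundary $S^3/\Gamma$, whose singular points are isolated and cyclic.

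By the cyclic case, it suffices to extend the given spin structure to the regular part of $E/G$. Near a regular point of the zero section, $E/G$ is $D^2\times D^2$, with the circle $U(1)/C$ rotating the second factor. Of the two spin structures on $D^2\times(D^2\setminus0)$, the one that extends is the one to which this circle action does not lift. So we must show that the action of $U(1)/C$ does not lift to the spin structure of $S^3/\Gamma$.

The preimage of $U(2)$ in $\mathrm{Spin}(4)$ is $SU(2)\times U(1)$, and the spin structure is a lift $\Gamma\to SU(2)\times U(1)$. If the circle action lifted, each $z\in C$ would be sent to $(1,z)$. Projection to the first factor would then give a homomorphism $G\to SU(2)$ lifting the inclusion $G\subset SO(3)$. This is impossible, because both lifts of an involution have order $4$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem B}]
We may assume that $N$ is connected. Let $T$, $Y$ and $K$ be associated to $(\Sigma,\gamma)=(\p A,\gamma)$ as in Section \ref{s:three}. The cobordism $T$ is obtained from $\Sigma$ by attaching $3$-handles, so the spin structure extends over $T$. So does $f|_\Sigma$, since $\pi_2(N)=0$. The extension is null-homotopic on each component of $Y$, because $N$ is aspherical and $\pi_1(N)$ is torsion-free.

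By Proposition \ref{p:fill}, $Y$ bounds a collared psc spin manifold $X_0$. Then $X=T\cup_YX_0$ is a collared psc spin manifold with boundary $(\Sigma,\gamma)$, and $f|_\Sigma$ extends to a map $f':X\to N$. Since $\Omega_3^{\mathrm{Spin}}=0$, we have $\Omega_4^{\mathrm{Spin}}(N)\cong\Omega_4^{\mathrm{Spin}}\cong\mathbb Z$, detected by the signature. It remains to show that $X\cup_\Sigma-A$ has signature zero.

Consider the closed spin orbifolds $\widehat A=A\cup_\Sigma-K$ and $\widehat X$, the latter obtained by capping $X_0$ with cones. They have the same oriented spin links. By \eqref{e:K}, the map $H_2(A;\Q)\to H_2(\widehat A;\Q)$ is onto. So the intersection form of $\widehat A$ vanishes, and since it is non-degenerate, $b_2(\widehat A)=0$. Theorem \ref{t:FF} gives $\ind D_{\widehat A}=0$. On the other hand, $\ind D_{\widehat X}=0$ because $\widehat X$ is psc. By Novikov additivity and \eqref{e:index},
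\[
\sign(X\cup_\Sigma-A)=\sign(\widehat X)-\sign(\widehat A)=8\big(\ind D_{\widehat A}-\ind D_{\widehat X}\big)=0.\qedhere
\]
\end{proof}

\section{Proof of Theorem A}\label{s:A}

We first cut out the singular set. For use in Corollary B, we require positive scalar curvature only near $S$.

\begin{prop}\label{p:cut}
Let $S$ be thin and $g\in L^\infty_E(M)\cap C^\infty(M\setminus S)$. Let $N\subset M$ be a $1$-handlebody with $S\subset\Int N$ and $R_g>0$ on $N\setminus S$. Then there are a compact smooth domain $A\subset\Int N$ with $S\subset\Int A$, and a smooth collared metric $g_0$ on $M_0=M\setminus\Int A$, such that $g_0$ is psc on $M_0\cap N$ and equals $g$ near $M\setminus\Int N$.
\end{prop}

\begin{proof}
Fix a smooth function $\eta:M\to[0,1]$, supported in $\Int N$ and equal to $1$ near $S$. The construction depends on a parameter $\eps\to0$, and the constants $c,C>0$ do not depend on it.

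Cover $S$ by finitely many balls $B(x_i,r_i)$ with $x_i\in S$ and $\eta=1$ on each $B(x_i,4r_i)$. Take smooth functions $0\le\beta_i\le1$, equal to $1$ on $B(x_i,r_i)$ and supported in $B(x_i,2r_i)$. Solve
\[
-\Delta w=\sum_ir_i^{-5/2}\beta_i\quad\text{on }N,\qquad w|_{\p N}=0,
\]
and define functions on $M$ by
\[
u=1+\eps^{-1}\eta w,\qquad h=\eps\eta u^2 .
\]
These are continuous on $M$ and smooth off $S$. By \eqref{e:green}, $w\geq cr_i^{-1/2}$ on $B(x_i,4r_i)$, so
\begin{equation}\label{e:hbig}
h\geq\frac{c}{\eps r_i}\quad\text{on }B(x_i,4r_i).
\end{equation}
Also $\|w\|_{L^1}\le C\sum r_i^{3/2}$, and $w$ is harmonic outside the balls $B(x_i,2r_i)$. We choose the cover with $\sum r_i^{3/2}\le\eps^2$, which is possible since $S$ is thin. Then
\begin{equation}\label{e:conv}
u\to1\quad\text{and}\quad h\to0\qquad\text{in }C^\infty_{\mathrm{loc}}(M\setminus S).
\end{equation}

Let $\Omega$ minimize
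\[
\mathcal A(\Omega)=\int_{\p^*\Omega}u^2\,dA_g-\int_\Omega hu^2\,dV_g
\]
among sets of finite perimeter in $M$ which are contained in $N$. Since $\cH^3(S)=0$, the first integral can be computed on $M\setminus S$, where $g$ is smooth. It is therefore lower semicontinuous and comparable to the background perimeter, so a minimizer exists. We refer to \cite{Mag} for the standard facts about such sets. Put $W=M\setminus\Omega$.

Let $\psi\geq0$ be Lipschitz and supported in $\Int N$. For almost every $t>0$, comparison with $\Omega\cup\{\psi>t\}$ gives
\[
\int_{\p^*\Omega\cap\{\psi>t\}}u^2+\int_{W\cap\{\psi>t\}}hu^2\le\int_{W\cap\{\psi=t\}}u^2 .
\]
Integrate in $t$, use the coarea formula, and take $\psi=\eps\eta v^2$. For every Lipschitz function $v$ on $M$ we obtain
\begin{equation}\label{e:trace}
\int_{\p^*\Omega}hv^2+\int_Wh^2v^2\le\int_W\Big(2h|v||\nabla v|+\eps u^2|\nabla\eta|v^2\Big).
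\end{equation}

\begin{claim}\label{c:in}
For small $\eps$, the set $\Omega$ contains every $B(x_i,r_i)$, up to a null set.
\end{claim}

\begin{proof}
Write $r=r_i$ and $m(s)=r^{-4}\vol(W\cap B(x_i,sr))$. For $v$ supported in $B(x_i,4r)$, the last term of \eqref{e:trace} vanishes, and Young's inequality gives
\[
\int_{\p^*\Omega}hv^2\le\int_W|\nabla v|^2,\qquad\int_Wh^2v^2\le4\int_W|\nabla v|^2 .
\]
The second inequality and \eqref{e:hbig} imply $m(2)\le C\eps^2$.

For $1\le s<t\le2$, let $v$ be a linear cutoff equal to $1$ on $B(x_i,sr)$ and to $0$ outside $B(x_i,tr)$. Apply the Sobolev inequality to the $BV$ function $v^2\mathbf 1_W$. Using the first inequality and $h\geq1/r$, we get
\[
r^3m(s)^{3/4}\le C\Big(\int_{\p^*\Omega}v^2+\int_W|\nabla v|\Big)\le Cr^3(t-s)^{-2}m(t).
\]
Thus $m_j=m(1+2^{-j})$ satisfies $m_{j+1}\le(C4^jm_j)^{4/3}$. If $m_0$ is below a threshold depending only on $C$, induction gives $m_j\le4^{-4j}m_0$. Hence $m(1)=0$ for small $\eps$, uniformly in $i$.
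\end{proof}

\begin{claim}\label{c:out}
Each compact subset of $M\setminus S$ is disjoint from the support of $\mathbf 1_\Omega$ once $\eps$ is small enough.
\end{claim}

\begin{proof}
Let $D$ be a finite union of open balls covering $S$. Comparison with $\Omega\cap D$ gives
\[
\int_{\p^*\Omega\setminus\overline D}u^2\le\int_{\p D}u^2+\int_{M\setminus D}hu^2 .
\]
By \eqref{e:conv}, the right-hand side tends to the area of $\p D$. Both $D$ and this area can be taken arbitrarily small, so the perimeter of $\Omega$ tends to zero on compact subsets of $M\setminus S$. Since $M\setminus S$ is connected and $\Omega$ misses $M\setminus N$, it follows that $\mathbf 1_\Omega\to0$ in $L^1_{\mathrm{loc}}(M\setminus S)$.

On a fixed compact subset of $M\setminus S$, the usual density estimate gives $\vol(\Omega\cap B(x,\rho))\geq c\rho^4$ for $x$ in the support of $\mathbf 1_\Omega$ and $\rho\le\rho_0$. By \eqref{e:conv}, $\rho_0$ is independent of $\eps$. This estimate uses only the competitors $\Omega\setminus B(x,\rho)$, so it is also valid along $\p N$. The claim follows.
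\end{proof}

By these claims, $\Sigma=\p\Omega$ is a compact subset of $\Int N\setminus S$. It is smooth by regularity theory, and from now on we take $W$ to be the corresponding compact manifold with boundary $\Sigma$. With $n$ the outward normal of $W$, the first variation formula is
\begin{equation}\label{e:EL}
H+2\p_n\log u+h=0\quad\text{on }\Sigma .
\end{equation}
Every component of $W\cap N$ meets $\p N$, since otherwise adding it to $\Omega$ would lower $\mathcal A$.

Outside $\supp\nabla\eta$ we have $\Delta u\le0$. By \eqref{e:conv} we can therefore choose smooth functions
\[
V\geq4\Delta u/u+2\eps u^2|\nabla\eta|,
\]
supported in a fixed compact subset of $\Int N\setminus S$, with $V\to0$ smoothly as $\eps\to0$.

\begin{claim}\label{c:form}
For every $v\in H^1(W)$,
\[
Q(v):=\int_W\big(6|\nabla v|^2+Vv^2\big)+2\int_\Sigma Hv^2\ \geq\ 4\int_Wu^2|\nabla(v/u)|^2 .
\]
\end{claim}

\begin{proof}
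Put $\xi=\nabla\log u$. Inequality \eqref{e:trace} and the divergence theorem give
\begin{align*}
2\int_\Sigma hv^2&\le\int_W\big(2|\nabla v|^2+2\eps u^2|\nabla\eta|v^2\big),\\
4\int_\Sigma v^2\langle\xi,n\rangle&=\int_W\big(8v\langle\nabla v,\xi\rangle+4v^2\Delta u/u-4v^2|\xi|^2\big).
\end{align*}
By \eqref{e:EL}, the left-hand sides add up to $-2\int_\Sigma Hv^2$. Hence
\[
Q(v)\geq\int_W\big(4|\nabla v|^2-8v\langle\nabla v,\xi\rangle+4v^2|\xi|^2\big)=4\int_W|\nabla v-v\xi|^2 .\qedhere
\]
\end{proof}

In particular, $Q$ is positive definite on functions which vanish outside $N$. The first eigenvalue of the corresponding mixed boundary problem on $W\cap N$ is thus positive. So $Q$ has a unique minimizer $v$ among functions equal to $1$ outside $N$, and
\[
-6\Delta v+Vv=0\ \text{ on }W\cap N,\qquad3\p_nv+Hv=0\ \text{ on }\Sigma .
\]
Since $|v|$ also minimizes, $v\geq0$. The strong maximum principle and Hopf's lemma give $v>0$.

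Let $\chi$ be a cutoff as in Section \ref{s:thin}, equal to $1$ outside $N$. By Claim \ref{c:out} it vanishes on $\Sigma$ for small $\eps$, so $\limsup_{\eps\to0}Q(v)\le6\int|\nabla\chi|^2$. This bound is arbitrarily small, and Claim \ref{c:form} shows that $\nabla(v/u)\to0$ in $L^2$. As $v=u=1$ on $\p N$, elliptic estimates and \eqref{e:conv} give $v\to1$ smoothly on compact subsets of $N\setminus S$.

Consider the metric $g_1=(1+\eta(v-1))^2g$ on $W$. It equals $g$ near $M\setminus\Int N$ and converges to $g$ in $C^\infty_{\mathrm{loc}}(M\setminus S)$. On the interior of $\{\eta=1\}$, formula \eqref{e:conf} gives $R_{g_1}=v^{-2}(R_g-V)$. Hence $g_1$ is psc on all of $W\cap N$ for small $\eps$, and $\Sigma$ is minimal. After a further small conformal change near $\Sigma$, we may assume that $\Sigma$ is strictly mean convex.

Finally, minimize the $g_1$-area of $\p^*A$ among sets with $\Omega\subset A\subset N$. The mean convex boundary $\Sigma$ is a barrier. The proof of Claim \ref{c:out} applies to $A$, with $g_1$-area in place of $\mathcal A$, since the competitors used there contain $\Omega$ when $\eps$ is small. So $A$ also stays away from $\p N$. Thus $\p A$ is a smooth stable minimal hypersurface in the interior of $W\cap N$, and Lemma \ref{l:collar} produces $g_0$.
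\end{proof}

\begin{proof}[\textbf{Proof of Theorem A}]
Choose $N\subset U$ by Lemma \ref{l:handle}, and let $A$ and $g_0$ be given by Proposition \ref{p:cut}. All further changes take place in $\Int N$. We treat its components one at a time, so we assume that $N$ is connected. Note that $N$ is spin and $H_2(N)=0$. In particular, every domain in $N$ has vanishing intersection form.

(1) Apply Theorem B to the inclusion $A\to N$ and the psc metric $g_0|_{\p A}$. The manifold
\[
N'=(N\setminus\Int A)\cup_{\p A}X
\]
has a psc metric equal to $g$ near $\p N'=\p N$. There is a spin bordism $\mathcal W$ from $N$ to $N'$, a product along the boundary, with a retraction $r:\mathcal W\to N$.

We now use the standard argument of stable classification, compare \cite{Kreck}. By spin $0$- and $1$-surgeries in the interior of $\mathcal W$, over which $r$ extends, we make $\mathcal W$ connected and $r_*:\pi_1(\mathcal W)\to\pi_1(N)$ an isomorphism. The pair $(\mathcal W,N)$ is then $1$-connected. Since $\dim\mathcal W=5$, it has a handle decomposition without $0$- and $1$-handles \cite[Theorem 3]{Wall1}. Let $N''$ be the level above the $2$-handles.

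The attaching circles of the $2$-handles are null-homotopic in $N$, because of $r$. So $N''$ is the connected sum of $N$ with some $S^2$-bundles over $S^2$. It is spin, so $N''\cong N\#k(S^2\times S^2)$ relative to the boundary. Seen from $N'$, the remaining handles have index at most $2$. Thus $N''$ is obtained from the disjoint union of $N'$ and some $4$-spheres by interior surgeries of codimension at least $3$. It therefore has a psc metric equal to $g$ near its boundary. Replacing $N$ by $N''$ proves (1).

(2) Let $K$ be the psc orbifold of Section \ref{s:three} bounded by $\p A$, and put $\widehat N=(N\setminus\Int A)\cup K$. As in the proof of Theorem B, the inclusion $\p A\to N$ extends over $K$. This gives a degree-one map $r:\widehat N\to N$ which is the identity near the boundary. Taking connected sums if necessary, we make $\widehat N$ connected.

Let $L_j$ be the kernel of the surjection $r_*:H_j(\widehat N;\Q)\to H_j(N;\Q)$. By Poincar\'e duality, the intersection pairings $L_j\times L_{4-j}\to\Q$ are perfect, see \cite[Lemma 2.2]{Wall2}. By \eqref{e:K}, every class in $H_2(\widehat N;\Q)$ comes from $N\setminus\Int A$, where the intersection form vanishes. Hence $L_2=0$.

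Suppose $L_1\neq0$, and take a loop representing a non-zero element of it. Its image in $\pi_1(N)\cong\pi_1(\p N)$ lies in the commutator subgroup. After multiplying by a null-homologous loop near $\p N$, we may assume that this image is trivial. Perform a psc surgery on the loop, in the regular part of $\widehat N$, and extend $r$. This lowers $\dim L_1$ by one and raises the Euler characteristic by two. Since
\[
\chi(\widehat N)-\chi(N)=\dim L_2-2\dim L_1,
\]
we still have $L_2=0$. After finitely many steps all the $L_j$ vanish. Replace $N$ by $\widehat N$, and let $F$ be the extension of $r$ by the identity. By the Mayer--Vietoris sequence, $F$ is an isomorphism on rational homology.
\end{proof}

\section{Proof of Corollaries A and B}\label{s:cors}

Both corollaries use a neck-stretching estimate. Its first conclusion is a case of Chen's theorem \cite[Theorem 1.2]{Chen}, and its second adapts LeBrun's argument \cite{Le1,Le2}.

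\begin{lemma}\label{l:SW}
Suppose $b^+(M)\geq2$ and $M$ has a Seiberg--Witten basic class. Let $A$ be a compact smooth domain in a $1$-handlebody $N\subset M$. Let $g_0$ be a collared metric on $M_0=M\setminus\Int A$ which is psc near $\Sigma=\p A$. Then $g_0$ is not psc everywhere. Moreover, $\int_{M_0}(R_{g_0})_-^2\geq32\pi^2\kappa^2$ for every $\kappa$ in the convex hull of the basic classes.
\end{lemma}

\begin{proof}
Surfaces in $M$ can be pushed off $N$, so $b^+(M_0)=b^+(M)$. By \cite[\S4]{APS}, the self-dual $L^2$ harmonic forms $\omega$ on $M_0\cup(\Sigma\times[0,\infty))$ form a space of this dimension, and they decay exponentially. On the end, $\omega$ has the exponentially decaying primitive $-\int_t^\infty\iota_{\p_t}\omega$. Cutting off this primitive gives closed forms $\omega_T\to\omega$ in $L^2$, supported in $P_T=M_0\cup(\Sigma\times[0,T])$. Their class $[\omega]\in H^2(M;\mathbb R)$ is independent of $T$ and satisfies $[\omega]^2=\|\omega\|_{L^2}^2$. These classes form a maximal positive subspace of $H^2(M;\mathbb R)$.

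Fix a collared metric on $A$ extending $g_0|_\Sigma$, and view $M$ as $M_0\cup(\Sigma\times[0,2T])\cup A$. Let $b$ be a basic class, and let $\theta$ be a self-dual form supported in $\Int M_0$. For every $T$ there is a solution of the Seiberg--Witten equations
\[
D\Phi=0,\qquad i\mathcal F^+=q(\Phi)+\theta,
\]
where the curvature form satisfies $[i\mathcal F]=2\pi b$, and $|q(\Phi)|^2=\frac18|\Phi|^4$. The Weitzenb\"ock formula gives, with a universal constant $C_0$,
\begin{equation}\label{e:W}
2\Delta|\Phi|^2\geq(R-C_0|\theta|)|\Phi|^2+|\Phi|^4 .
\end{equation}
By the maximum principle, $|\Phi|$ is bounded independently of $T$, and on the psc neck $|\Phi|^2\le C(e^{-ct}+e^{-c(2T-t)})$. So $\|\mathcal F^+\|_{L^2}$ is bounded, and hence so is $\|\mathcal F\|_{L^2}^2=2\|\mathcal F^+\|_{L^2}^2-4\pi^2b^2$.

Integrate \eqref{e:W} against a cutoff equal to $1$ on $P_T$ and supported in $P_{T+1}$. As $T\to\infty$ we get
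\[
\int_{P_T}|\Phi|^4\le\int_{M_0}(R_{g_0}-C_0|\theta|)_-^2+o(1).
\]
Also $2\pi b\cdot[\omega]=\int i\mathcal F\wedge\omega_T=\int_{P_T}i\mathcal F^+\wedge\omega+o(1)$. Therefore
\begin{equation}\label{e:SW}
\Big|2\pi b\cdot[\omega]-\int\theta\wedge\omega\Big|\le\frac1{\sqrt8}\big\|(R_{g_0}-C_0|\theta|)_-\big\|_{L^2}\|\omega\|_{L^2}.
\end{equation}

If $g_0$ were psc, then $\int\theta\wedge\omega$ would take the same value for all small $\theta$. Every $\omega$ would vanish on $M_0$, hence everywhere by unique continuation, contradicting $b^+>0$. For the second assertion take $\theta=0$. By convexity, \eqref{e:SW} holds with $\kappa$ in place of $b$. Let $[\omega]=\kappa^+$ be the orthogonal projection of $\kappa$ to our maximal positive subspace. This gives $\int(R_{g_0})_-^2\geq32\pi^2(\kappa^+)^2\geq32\pi^2\kappa^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary A}]
Suppose $\Ric_g\not\equiv0$. We first make the scalar curvature positive, as in \cite{LM}. If $R_g\not\equiv0$, put $g'=g$ and $V=R_g/(1+R_g)$. Then the lowest eigenvalue $\lambda$ of $-6\Delta_{g'}+V$ on $H^1(M)$ is positive. If $R_g\equiv0$, choose $0\le\beta\in C^\infty_c(M\setminus S)$ with $\beta\Ric_g\not\equiv0$, and put $g'=g-t\beta\Ric_g$ and $V=R_{g'}$. At $t=0$ the eigenvalue $\lambda$ is zero and has derivative $\vol(M)^{-1}\int\beta|\Ric_g|^2$, so $\lambda>0$ for small $t>0$.

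In either case $V$ is bounded and $V\le R_{g'}$. The first eigenfunction $v$ is continuous and positive on $M$, and smooth off $S$. By \eqref{e:conf}, $v^2g'$ is a uniformly Euclidean metric which is psc on $M\setminus S$.

In case (i) this contradicts Theorem A. In case (ii), lift the metric to the finite cover, where its singular set is again thin. Lemma \ref{l:handle} and Proposition \ref{p:cut} give a psc metric $g_0$, contradicting Lemma \ref{l:SW}. So $g$ is Ricci-flat on $M\setminus S$.

By \cite[Theorem 1.2]{AS}, a uniformly Euclidean metric on a closed $4$-manifold which is Einstein off a closed set of Assouad dimension less than $\frac43$ extends smoothly, possibly for a different smooth structure. This proves the last assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary B}]
Suppose $R_g\geq-\Lambda$ with $\Lambda>0$. Fix a $1$-handlebody $N$ around $S$, and a cutoff $\eta$ as in Section \ref{s:A}. Take smooth functions $0\le f_j\le1$, equal to $1$ near $S$, whose supports shrink to $S$. Solve $-\Delta w_j=f_j$ on $N$ with $w_j|_{\p N}=0$. By \eqref{e:green}, $w_j\to0$ uniformly, and the convergence is smooth away from $S$.

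Put $v_j=1+\Lambda\eta w_j$ and $g_j=v_j^2g$. For large $j$ we have $-6\Delta v_j+R_gv_j\geq4\Lambda$ near $S$, so $g_j$ is psc there. Since $\Delta v_j\le0$ outside $\supp\nabla\eta$,
\[
\int(R_{g_j})_-^2\,dV_{g_j}=\int(R_g-6\Delta v_j/v_j)_-^2\,dV_g\le\int(R_g)_-^2\,dV_g+o(1).
\]
Apply Proposition \ref{p:cut} to $g_j$, in a smaller $1$-handlebody on which $g_j$ is psc off $S$. This does not change the left-hand integral, which is therefore at least $32\pi^2\kappa^2$ by Lemma \ref{l:SW}. Now let $j\to\infty$.
\end{proof}

\appendix
\section{Two topological arguments}

\begin{proof}[Proof of Lemma \ref{l:handle}]
Inside the given neighborhood choose a compact smooth domain $P\neq M$ with $S\subset\Int P$. Let $\rho:P\to[0,5]$ be a self-indexing Morse function with $\p P=\rho^{-1}(5)$ a regular level, and let $\phi_t$ be the flow of $-(5-\rho)\nabla\rho$. The points which flow to critical points of index at least $2$ form a finite union $E$ of submanifolds of dimension at most $2$.

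Take a smooth family $\Psi_y$ of diffeomorphisms supported in $\Int P$, with $y$ in a ball of $\mathbb R^m$, such that $y\mapsto\Psi_y(x)$ is a submersion for all $x$ near $S$. The set of pairs $(x,y)$ with $x\in S$ and $\Psi_y(x)\in E$ is locally diffeomorphic to a subset of $S\times E\times\mathbb R^{m-4}$. Its Hausdorff dimension is at most $m-\frac12$, so $\Psi_y(S)\cap E=\emptyset$ for some $y$. By compactness, $\phi_t\Psi_y(S)\subset\{\rho<\frac32\}$ for large $t$. The domain $N=(\phi_t\Psi_y)^{-1}\{\rho\le\frac32\}$ is oriented and built from $0$- and $1$-handles, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:mazur}]
In $S^4=\mathbb R^4\cup\{\infty\}$ consider the annuli $A_j=\{2^{-j-1}\le|x|\le2^{-j}\}$, $j\geq0$. Form a manifold $E$ from $S^4\setminus\{0\}$ by adding a summand $Z$ inside $A_j$ for even $j$, and a summand $Z'$ for odd $j$. Give $E$ a smooth metric, Euclidean near each $\p A_j$, for which the $(j+2)$-nd piece is a copy of the $j$-th piece scaled by $\frac14$.

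The union of two consecutive pieces is diffeomorphic to $A_j\cup A_{j+1}$ by a map which is the identity near the boundary. Group the pieces as $(0,1),(2,3),\dots$, and use rescaled copies of one such map. This gives a diffeomorphism $E\to S^4\setminus\{0\}$ whose differential and inverse differential are bounded. The grouping $(1,2),(3,4),\dots$ gives a diffeomorphism $E\to Z\setminus\{\mathrm{pt}\}$ with the same property, relative to a smooth metric on $Z$. Transporting the round metric from $S^4\setminus\{0\}$ to $Z\setminus\{\mathrm{pt}\}$ proves the proposition.
\end{proof}

\end{document}
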